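# The sharp threshold for quasi-Gaussianity of the stochastic Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Navier–Stokes equations on $\mathbb T^d$, $d\ge2$, with dissipation $(-\Delta)^\gamma$ and additive power-law noise. Let $\mu$ be the Gaussian invariant measure of the linear equation, with samples of Hölder regularity just below $\alpha>0$. For $\gamma>1/2$ we prove that the law of the solution at any positive time, before blow-up, is equivalent to $\mu$ if $2\gamma>d/2+(1-\alpha)_+$, and is singular with respect to $\mu$ otherwise. Singularity also holds for $\gamma\le1/2$ in the classical regime $\alpha>1$. For the ordinary three-dimensional equations, every stationary Leray solution has a law equivalent to $\mu$ if $\alpha>1/2$, and singular with respect to $\mu$ if $\alpha\le1/2$.

## 1. Introduction

Velocity fields are real, divergence free and of mean zero, and $H$ is the corresponding $L^2$ space. Let $\Pi$ be the Leray projector. Fix $\alpha,\gamma>0$ and put
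$$\Lambda=(-\Delta)^{1/2},\qquad A=\Lambda^{2\gamma},\qquad B(f,g)=\Pi(f\cdot\nabla g),\qquad s=\alpha+d/2 .$$
With $W$ a cylindrical Wiener process on $H$, we study
$$du+\big(Au+B(u,u)\big)\,dt=\sqrt2\,\Lambda^{\gamma-s}dW. \tag{1}$$
The linear equation has invariant measure $\mu=\mathcal N(0,\Lambda^{-2s})$. The *quasi-Gaussianity problem* asks whether the laws of solutions of (1), and in particular the invariant measures, have the same null sets as $\mu$.

### Previous results

In dimension two, Mattingly and Suidan [MS] proved equivalence for hyperviscosity, $\gamma>1$. The best result I know is due to Coe, Hairer and Tolomeo [CHT]. They prove equivalence for $\gamma=1$, $\alpha>0$, and for $\gamma\in(2/3,1]$, $\alpha>2-\gamma$. They ask how far this can be pushed. They also expect absolute continuity before blow-up when $\gamma\in(2/3,1)$ and $\alpha>2-2\gamma$ [CHT, Remark 1.5]. Hairer, Kusuoka and Nagoji [HKN] give a singularity criterion for SPDEs, but a cancellation prevents its use for (1), as explained in [CHT].

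In dimension three, Gaussian equivalence was known, to my knowledge, only with hyperviscosity; for example, Ferrario [F] treats $\gamma>1+d/2$. For $\gamma=1$, Debussche and Romito [DR] point out the lack of a reference measure, and instead obtain densities for finite-dimensional functionals. The ergodic theory of Markov selections [FR, R1] does not compare their invariant measures with a Gaussian.

### New results

The threshold is
$$2\gamma>\frac d2+(1-\alpha)_+ . \tag{E}$$
It implies $\gamma>1/2$. When $\gamma>1/2$ and $0<a<\alpha$, equation (1) is locally well posed in the Hölder–Besov space $\mathcal C^a$. Let $\zeta$ be the lifetime of the solution, and set
$$P_t(x,E)=\mathbb P_x(\zeta>t,\ u(t)\in E).$$

**Theorem A (equivalence).** Assume (E). For every $a\in(0,\alpha)$, $x\in\mathcal C^a$ and $T>0$, the measures $P_T(x,\cdot)$ and $\mu$ are equivalent.

**Theorem B (singularity).** Assume that (E) fails. Suppose that either $\gamma>1/2$ and $0<a<\alpha$, or $\gamma>0$ and $1<a<\alpha$. There is a Borel set $\mathcal G\subset H$ with $\mu(\mathcal G)=1$ and the following property. Every adapted solution of (1) that is continuous in $\mathcal C^a$ on $[0,\zeta)$, for a stopping time $\zeta$, satisfies
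$$\mathbb P(\zeta>T,\ u(T)\in\mathcal G)=0\qquad\text{for every }T>0 .$$

The next theorem concerns Leray solutions, defined in Section 6. It assumes neither uniqueness nor global regularity.

**Theorem C (3D Navier–Stokes).** Let $d=3$, $\gamma=1$, and let $u$ be any Leray solution.

1. If $\alpha>1/2$, then $\mu\ll\mathrm{Law}(u(t))$ for every $t>0$, and $\mathrm{Law}(u(t))\sim\mu$ for almost every $t$. For an almost sure Markov family of Leray solutions, equivalence holds for every $t>0$ and every initial datum in $H$.
2. If $\alpha\le1/2$, then $\mathrm{Law}(u(t))\perp\mu$ for almost every $t$.

In particular, the one-time law of any stationary Leray solution is equivalent to $\mu$ if $\alpha>1/2$, and singular with respect to $\mu$ otherwise.

The noise in Theorem C is of trace class exactly when $\alpha>1$, so that whole range falls under part 1.

**Corollary D.**

1. Let $d=2$, $\gamma\in(1/2,1]$ and $\alpha>2-\gamma$. Then (1) has a unique invariant probability measure on $\mathcal C^a$, $0<a<\alpha$, and it is equivalent to $\mu$.
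2. Under (E), the law of the blow-up time $\zeta$, restricted to $(0,\infty)$, is absolutely continuous with respect to Lebesgue measure.

Thus the exponent $2/3$ of [CHT] improves to $1/2$, which is optimal by Theorem B. Their expected range $\alpha>2-2\gamma$ is confirmed and is also optimal.

No claim is made when both $\gamma\le1/2$ and $\alpha\le1$. For $\gamma\le1/2$, Theorem B concerns whichever $\mathcal C^a$ solutions exist; the classical energy method supplies local ones for large $\alpha$.

### Ideas and credit

We follow two ideas used by Röckner, Zhu and Zhu [RZZ] for the stochastic quasi-geostrophic equation. The first is to compare two solutions in a norm much weaker than the one in which they are bounded. The second, due to Flandoli and Romito [FR], is to exploit nondegenerate noise in a regular local problem and then transfer the conclusion to weak and Markov solutions.

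From [CHT] we take the idea of a twisted nonlinearity that preserves $\mu$. We replace their use of the linearised flow, which causes the restriction $\gamma>2/3$, by a feedback control on a growing number of modes, in the spirit of Lebeau and Robbiano [LR]. The control has finitely many modes at each time, so a weak-norm estimate suffices to bound its cost.

For singularity we use explicit statistics, as in [HKN]. We treat the transport cancellation by an increment identity of the kind used by Duchon and Robert [DuR].

## 2. Notation and local theory

The torus has normalised measure. We write $\hat f_k$ for Fourier coefficients and $\Pi_k$ for the projection onto $k^\perp$. Under $\mu$ we have $\mathbb E[\hat u_k\otimes\hat u_{-k}]=|k|^{-2s}\Pi_k$.

Let $L$ range over $1,2,4,\dots$. Choose a smooth radial $\psi$, supported in $\{1/2\le|\kappa|\le2\}$, with $\sum_L\psi(k/L)^2=1$ for $|k|\ge1$. Choose a smooth radial $\chi$ with values in $[0,1]$, equal to $1$ for $|\kappa|\le1$ and to $0$ for $|\kappa|\ge2$. Let $\Delta_L$ and $S_N$ have symbols $\psi(k/L)$ and $\chi(k/N)$. Put
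$$\|f\|_a=\sup_LL^a\|\Delta_Lf\|_{L^\infty},\qquad \|f\|_*=\sum_L\|\Delta_Lf\|_{L^\infty}.$$
The space $\mathcal C^a$ is the closure of smooth fields in $\|\cdot\|_a$. For $a>0$,
$$\|f\|_0\lesssim\|f\|_{L^\infty}\lesssim\|f\|_*\lesssim\|f\|_a .$$

If $m$ is smooth and supported in a fixed annulus, the multiplier $m(k/L)$ is bounded on $L^\infty$, uniformly in $L$, in terms of finitely many derivatives of $m$. We also use the standard estimates
$$\|e^{-tA}f\|_{b+\theta}\lesssim t^{-\theta/(2\gamma)}\|f\|_b\quad(\theta\ge0),\qquad \|B(f,g)\|_{a-1}\lesssim\|f\|_a\|g\|_a\quad(a>0). \tag{2}$$
The solution of the linear equation, started from $0$ or from $\mu$, has all moments in $C([0,T];\mathcal C^a)$ for every $a<\alpha$.

Let $\gamma>1/2$ and $0<a<\alpha$. Picard iteration using (2) gives a unique maximal mild solution of (1) in $\mathcal C^a$. It is Markov, and its norm diverges at $\zeta$ if $\zeta<\infty$. By bootstrapping, it is continuous in every $\mathcal C^b$, $b<\alpha$, on $(0,\zeta)$. Local existence, uniqueness and the blow-up criterion hold equally for any drift $\mathcal C^a\to\mathcal C^{a-1}$ that is Lipschitz on bounded sets.

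## 3. A reference equation that preserves $\mu$

Define
$$V_L(f,g)=\Lambda^{-s}\Delta_LB\big(S_{L/16}f,\ \Delta_L\Lambda^sg\big),\qquad \tilde B=\sum_LV_L .$$

**Lemma 1.** For every $b\in\mathbb R$,
$$\|\tilde B(f,g)\|_{b-1}\lesssim\|f\|_{L^\infty}\|g\|_b, \tag{3}$$
and the same bound holds for every partial sum. If $a>0$, $a\ne1$ and $\beta=a-(1-a)_+$, then
$$\|\tilde B(u,u)-B(u,u)\|_\beta\lesssim\|u\|_a^2 . \tag{4}$$

*Proof.* The field $V_L(f,g)$ has frequencies comparable to $L$ and supremum norm $\lesssim L^{1-b}\|f\|_{L^\infty}\|g\|_b$. This gives (3).

For (4), let $\|u\|_a=1$, $f_L=S_{L/16}u$ and $g_L=\Delta_L\Lambda^su$. Then
$$B(u,u)-\tilde B(u,u)=\sum_L\Pi\,[f_L\cdot\nabla,\ \Lambda^{-s}\Delta_L]\,g_L+\sum_LB(u-f_L,\Delta_L^2u).$$
The convolution kernel of $\Lambda^{-s}\Delta_L$ has first absolute moment $\lesssim L^{-s-1}$. Hence the $L$-th commutator, which has frequencies comparable to $L$, is bounded by
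$$CL^{-s-1}\|\nabla f_L\|_{L^\infty}\|\nabla g_L\|_{L^\infty}\lesssim L^{(1-a)_+-a}=L^{-\beta}.$$
Now apply $\Delta_N$ to the second sum. If $L\le N/32$, only frequencies comparable to $N$ in the first argument contribute, and the term is $\lesssim N^{-a}L^{1-a}$. If $L>N/32$, the divergence form of $B$ gives the bound $CNL^{-2a}$. Both bounds sum to at most $CN^{-\beta}$. ∎

**Lemma 2.** Let $\gamma>1/2$ and $0<a<\alpha$. If $v(0)$ has law $\mu$ and is independent of $W$, then
$$dv+\big(Av+\tilde B(v,v)\big)dt=\sqrt2\,\Lambda^{\gamma-s}dW \tag{5}$$
has a pathwise unique global solution in $\mathcal C^a$, and $v(t)$ has law $\mu$ for every $t$.

*Proof.* The vector field $v\mapsto V_L(v,v)$ is finite dimensional. It moves only the modes $L/2\le|k|\le2L$. On these it acts by a linear map that is skew-symmetric in $H^s$, with coefficients depending only on the modes $|k|\le L/8$. It therefore has zero divergence and is tangent to the spheres of $H^s$.

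Replace $\tilde B$ in (5) by $\tilde B_M=\sum_{L\le M}V_L$. The result is a finite-dimensional SDE together with independent Ornstein–Uhlenbeck modes. Tangency gives non-explosion, and the two properties together show that the Gaussian density solves the stationary Fokker–Planck equation. Thus the solution $v^M$ is stationary with law $\mu$.

Fix $a'\in(a,\alpha)$. By (2), (3) and Hölder's inequality, for large $p$,
$$\sup_{t\le T}\Big\|\int_0^te^{-(t-r)A}\tilde B_M(v^M,v^M)\,dr\Big\|_{a'}\lesssim\Big(\int_0^T\|v^M(r)\|_{a'}^{2p}dr\Big)^{1/p}.$$
Stationarity now gives $\sup_M\mathbb E\sup_{t\le T}\|v^M(t)\|_{a'}<\infty$.

For $M'>M$ we have $\|(\tilde B_{M'}-\tilde B_M)(f,f)\|_{a-1}\lesssim M^{a-a'}\|f\|_{a'}^2$. With probability at least $1-C/R$, both $v^M$ and $v^{M'}$ are bounded by $R$ in $\mathcal C^{a'}$ on $[0,T]$. On that event the singular Gronwall inequality gives
$$\sup_{t\le T}\|v^M-v^{M'}\|_a\le C_RM^{a-a'} .$$
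So $(v^M)$ is Cauchy in probability in $C([0,T];\mathcal C^a)$. Its limit solves (5) and has marginals $\mu$. Uniqueness follows from (2) and (3). ∎

## 4. Proof of Theorem A

By smoothing and the Markov property at a small positive time, it suffices to treat $a$ close to $\alpha$. Choose $a<\alpha$, $a\ne1$, so that $\beta=a-(1-a)_+$ satisfies
$$s-\beta<2\gamma . \tag{6}$$
This is possible by (E). We also have $\gamma+\beta>0$. Indeed, if $\gamma\le1$ then $\gamma+\beta>s-\gamma>0$, and if $\gamma>1$ we use $\beta>-1$.

### Step 1. The coupling

Fix $R\ge1$, and let $K=K(R)$ be a large number chosen below. Put
$$t_j=T(1-2^{-2\gamma j}),\qquad I_j=[t_j,t_{j+1}],\qquad N_j=2^jK\qquad(j\ge0).$$
Then $|I_j|N_j^{2\gamma}=T(1-2^{-2\gamma})K^{2\gamma}$ for every $j$.

Let $u$ solve (1) from $x$. Let $v(0)$ be $\mathcal F_0$-measurable with law $\mu$. Solve, successively on each $I_j$,
$$dv+\big(Av+\tilde B(v,v)\big)dt=h\,dt+\sqrt2\,\Lambda^{\gamma-s}dW,$$
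where
$$\rho=u-v,\qquad Z=\tilde B(v,v)-B(u,u),\qquad h=S_{N_j}\big(Z+N_j^{2\gamma}\rho\big).$$
By the local theory, this defines an adapted process up to
$$\tau=T\wedge\inf\{t<T:\ \max(\|u(t)\|_a,\|v(t)\|_a)\ge R\}.$$
The noise cancels in the difference. On $I_j$,
$$\partial_t\rho+\big(A+N_j^{2\gamma}S_{N_j}\big)\rho=(I-S_{N_j})Z .$$

As a function of $k/L$ on a fixed annulus, the symbol
$$\frac{|k|^{2\gamma}+N^{2\gamma}\chi(k/N)}{\max(L,N)^{2\gamma}}$$
is bounded below and has bounded derivatives, uniformly in $L$ and $N$. On the $L$-th block, the semigroup of $A+N^{2\gamma}S_N$ therefore has $L^\infty$ norm at most $C_0e^{-ct\max(L,N)^{2\gamma}}$, with $C_0\ge1$. For $t\in I_j$ with $t\le\tau$, Duhamel's formula gives
$$\|\Delta_L\rho(t)\|_{L^\infty}\le C_0e^{-c(t-t_j)N_j^{2\gamma}}\|\Delta_L\rho(t_j)\|_{L^\infty}+C\,\mathbf 1_{L>N_j/2}\,L^{-2\gamma}\sup_{[t_j,t)}\|\Delta_LZ\|_{L^\infty}. \tag{7}$$
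The constants do not depend on $R$, $K$ or $j$.

### Step 2. The difference is bounded in the strong norm

Before $\tau$ we have $\|Z\|_{a-1}\lesssim R^2$. Thus (7) gives
$$\|\rho(t)\|_a\le C_0e^{-c(t-t_j)N_j^{2\gamma}}\|\rho(t_j)\|_a+CR^2K^{1-2\gamma}.$$
For large $K$, the first coefficient is at most $1/2$ at $t=t_{j+1}$. Since $\gamma>1/2$, iterating and enlarging $K$ yields
$$\|\rho(t)\|_a\le C_0\|x-v(0)\|_a+1\qquad(t\le\tau,\ t<T). \tag{8}$$

### Step 3. The difference decays in the weak norm

Assume $\tau>0$, so that $\|\rho(0)\|_*\lesssim R$. Write
$$Z=\big(\tilde B(u,u)-B(u,u)\big)-\tilde B(\rho,u)-\tilde B(v,\rho).$$
By (4), and by (3) with $b=0$,
$$\|\Delta_LZ\|_{L^\infty}\lesssim R^2L^{-\beta}+RL\|\rho\|_* . \tag{9}$$
Let $\sigma=2\gamma+\beta>0$, $r_j=\|\rho(t_j)\|_*$ and $m_j=\sup_{I_j\cap[0,\tau]}\|\rho\|_*$. Insert (9) in (7) and sum over $L$:
$$\|\rho(t)\|_*\le C_0e^{-c(t-t_j)N_j^{2\gamma}}r_j+CR^2N_j^{-\sigma}+CRK^{1-2\gamma}m_j .$$
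For $K$ large we can absorb the last term. We obtain
$$m_j\le2C_0r_j+2CR^2N_j^{-\sigma},\qquad r_{j+1}\le2^{-\sigma-1}r_j+2CR^2N_j^{-\sigma},$$
the second whenever $t_{j+1}\le\tau$. Fix such a $K=K(R)$. By induction,
$$m_j\le C_RN_j^{-2\gamma-\beta}\qquad\text{whenever }t_j\le\tau, \tag{10}$$
with a deterministic constant $C_R$.

### Step 4. The control has bounded cost

On $I_j\cap[0,\tau)$, estimates (9) and (10) give
$$\|\Delta_Lh\|_{L^\infty}\le C_R\,\mathbf 1_{L\le4N_j}\big(L^{-\beta}+N_j^{-\beta}\big).$$
Summing over $L$,
$$\|\Lambda^{s-\gamma}h\|_{L^2}\le C_R\big(1+N_j^{-\beta}+N_j^{s-\gamma-\beta}\big)\log N_j .$$
Since $|I_j|\le C_RN_j^{-2\gamma}$,
$$\int_0^\tau\|\Lambda^{s-\gamma}h\|_{L^2}^2dt\le C_R\sum_j\Big(N_j^{-2\gamma}+N_j^{-2(\gamma+\beta)}+N_j^{2(s-\beta-2\gamma)}\Big)\log^2N_j .$$
The right side is deterministic. It is finite by (6) and $\gamma+\beta>0$.

### Step 5. Change of measure

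By Novikov's criterion and Girsanov's theorem, there is a probability $\mathbb Q_R\sim\mathbb P$, equal to $\mathbb P$ on $\mathcal F_0$, under which
$$\tilde W(t)=W(t)+2^{-1/2}\int_0^{t\wedge\tau}\Lambda^{s-\gamma}h\,dr$$
is a cylindrical Wiener process. Let $\tilde v$ be the solution of (5) from $v(0)$ driven by $\tilde W$. Its law under $\mathbb Q_R$ does not depend on $R$, and $\tilde v(T)$ has law $\mu$. By uniqueness, $v=\tilde v$ before $\tau$.

On $G_R=\{\tau=T\}$ the blow-up criterion gives $\zeta>T$, and (10) gives $u(T)=\tilde v(T)$. Hence, for every Borel set $E$,
$$\mathbb Q_R(G_R,\ u(T)\in E)\le\mu(E)\le\mathbb Q_R(G_R,\ u(T)\in E)+\mathbb Q_R(G_R^c). \tag{11}$$

On $G_R^c$, estimate (8) shows that *both* $\|u(\tau)\|_a$ and $\|\tilde v(\tau)\|_a$ are at least $R-C_0\|x-v(0)\|_a-1$. Therefore, as $R\to\infty$,
$$\mathbb P(G_R^c,\ \zeta>T)\le\mathbb P\Big(\zeta>T,\ \sup_{[0,T]}\|u\|_a+C_0\|x-v(0)\|_a+1\ge R\Big)\to0,$$
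$$\mathbb Q_R(G_R^c)\le\mathbb Q_R\Big(\sup_{[0,T]}\|\tilde v\|_a+C_0\|x-\tilde v(0)\|_a+1\ge R\Big)\to0 .$$

If $\mu(E)=0$, then (11) gives $\mathbb P(G_R,\ u(T)\in E)=0$ for every $R$, and the first limit gives $P_T(x,E)=0$. If $P_T(x,E)=0$, then (11) gives $\mu(E)\le\mathbb Q_R(G_R^c)\to0$. ∎

## 5. Proof of Theorem B

We construct statistics that converge to zero under $\mu$ and to a nonzero limit under the law of $u(T)$. They are cubic for $\alpha<1$ and quadratic for $\alpha\ge1$.

### 5.1. Localisation

Fix $T$ and $R$, and now let $\tau=\zeta\wedge\inf\{t<\zeta:\|u(t)\|_a\ge R\}$. Since $R$ is arbitrary, it suffices to work on $\{\tau>T\}$.

We write $X_N(t)=O(b_N)$ if $\|\mathbf 1_{t<\tau}X_N(t)\|_{L^p(\Omega)}\lesssim b_N$ for every $p<\infty$, uniformly in large $N$ and in $t$ in compact subsets of $(0,T]$. The letter $\nu$ denotes a positive exponent that may decrease from line to line. Put $E_N(u)^2=\sum_{|k|\ge N}|\hat u_k|^2$.

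Suppose $\gamma>1/2$. Let $z$ be a stationary solution of the linear equation driven by $W$, enlarging the probability space if necessary, and let $y=u-z$. By Duhamel's formula on $[t/2,t]$ and (2), a bound $\|u\|_b=O(1)$ with $b>0$ implies $\|y\|_{b'}=O(1)$ for all $b'<b+2\gamma-1$. After finitely many iterations,
$$\|u\|_b=O(1)\quad(b<\alpha),\qquad\|y\|_{\alpha+\nu}=O(1). \tag{12}$$
Together with Gaussian moment bounds for $z$, this gives
$$E_N(u)=O(N^{-\alpha}),\qquad\|\Delta_Nu\|_{L^4}=O(N^{-\alpha}). \tag{13}$$
If $\alpha>1$, then $\|u\|_{1+\nu}=O(1)$ for every $\gamma>0$, by (12) or by hypothesis.

### 5.2. Forms at frequency $N$

For $n\in\{2,3\}$ and $\ell\in\mathbb Z^d$, with $\ell=0$ when $n=3$, consider
$$F(u)=\sum_{k_1+\dots+k_n=\ell}\varphi(k_1/N,\dots,k_n/N)[\hat u_{k_1},\dots,\hat u_{k_n}]. \tag{14}$$
The symbol $\varphi$ is smooth, takes values in $n$-linear forms on $\mathbb C^d$, and is supported where $C_1^{-1}\le|\kappa_i|\le C_1$ for all $i$. All estimates below are uniform over symbols with uniformly bounded derivatives. Composing the $i$-th slot of $\varphi$ with $\Pi_{\kappa_i}$ does not change $F$ on $H$ and makes it insensitive to gradients. Set
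$$\dot F(u)=DF(u)[B(u,u)] .$$

After this composition, write $\varphi(\kappa)=\int\Phi(\eta)e^{i\kappa\cdot\eta}d\eta$, with $\Phi$ a Schwartz function. Put $\delta_ju=u(x+\eta_j/N)-u(x)$ and $U=(\delta_1u,\dots,\delta_nu)$.

**Lemma 3.** For continuous $u\in H$,
$$\dot F(u)=\iint e^{-i\ell\cdot x}\Big(-N\sum_j(\delta_ju\cdot\nabla_{\eta_j}\Phi)[U]+i(\ell\cdot u(x))\,\Phi[U]\Big)d\eta\,dx . \tag{15}$$
If $n=2$, then for some $c=c(C_1)>0$,
$$|\dot F(u)|\lesssim(1+|\ell|)\,\|u\|_{W^{1,\infty}}E_{cN}(u)^2 . \tag{16}$$

*Proof.* By approximation we may take $u$ smooth. The integral of $\Phi$ in each $\eta_j$ vanishes, so $F(u)=\iint e^{-i\ell\cdot x}\Phi[U]$. The vector field
$$X=u(x)\cdot\nabla_x+N\sum_j\delta_ju\cdot\nabla_{\eta_j}$$
is divergence free in $(x,\eta)$, and $X(\delta_ju)=\delta_j(u\cdot\nabla u)$. Integrating by parts gives (15).

For (16), split $u=S_{cN}u+f$ with $4c<1/C_1$. By frequency support, the parts of the cubic form $\dot F(u)$ of degree $0$ and $1$ in $f$ vanish. Estimate the other parts using (15), with two factors $f$ in $L^2$ and the remaining factor in $L^\infty$. In the first term of (15), that remaining increment is $\lesssim|\eta|N^{-1}\|u\|_{W^{1,\infty}}$. ∎

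Let $F_r$ be the form with symbol $\varphi(\kappa)\exp(-rN^{2\gamma}\sum_i|\kappa_i|^{2\gamma})$. This symbol is $e^{-crN^{2\gamma}}$ times a symbol with uniformly bounded derivatives. Put $F^\circ=F-\int F\,d\mu$.

The Ornstein–Uhlenbeck generator applied to $F_r^\circ$ equals $\partial_rF_r^\circ$. For $n=2$, the Itô correction is $-\partial_r\int F_r\,d\mu$. For $n=3$ it vanishes, because a contraction would force the third frequency to be zero. Itô's formula therefore gives, on $\{t<\tau\}$,
$$F^\circ(u(t))=F^\circ_{t/2}(u(t/2))-\int_{t/2}^t\dot F_{t-r}(u(r))\,dr+\mathcal M_F(t), \tag{17}$$
where
$$\mathcal M_F(t)=\sqrt2\int_{t/2}^t\mathbf 1_{r<\tau}\,DF_{t-r}(u(r))[\Lambda^{\gamma-s}dW(r)] .$$
The first term on the right of (17) is $O(N^{-q})$ for every $q$.

The $L^2$ norm of the gradient of $F$ is $\lesssim E_{cN}(u)$ for $n=2$. By the kernel representation, it is $\lesssim\sum_{L\sim N}\|\Delta_Lu\|_{L^4}^2$ for $n=3$. If these quantities are $O(b_N)$, the Burkholder and Minkowski inequalities give
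$$\mathcal M_F=O(N^{-s}b_N). \tag{18}$$

**Lemma 4.** Let $\alpha\ge1$. Then $E_N(u)=O(N^{-\alpha})$, and every quadratic form (14) satisfies
$$F(u(t))=\int F\,d\mu+O\big((1+|\ell|)N^{-2\alpha-\nu}\big), \tag{19}$$
uniformly in $\ell$.

*Proof.* Let $\alpha>1$ and suppose $E_N(u)=O(N^{-b})$, which holds for $b=0$. Apply (16)–(18) to $F(u)=\|\Delta_Nu\|_{L^2}^2$:
$$\|\Delta_Nu\|_{L^2}^2=O\big(N^{-2\alpha}+N^{-2\gamma-2b}+N^{-s-b}\big).$$
Thus $b$ improves to $\min\{\alpha,\ b+\gamma,\ (s+b)/2\}$. Since $s>\alpha$, we reach $b=\alpha$ in finitely many steps. Applying (16)–(18) to a general $F$ now gives (19).

If $\alpha=1$, then $\gamma>1/2$ and the first claim is in (13). By (12) and (15), $\dot F(u)=O((1+|\ell|)N^{-2+\varepsilon})$ for every $\varepsilon>0$. Then (17) and (18) give (19). ∎

By (13), (18) and Lemma 4, for $n=2$, $\alpha\ge1$ and for $n=3$, $\alpha<1$,
$$\mathcal M_F=O(N^{-n\alpha-d/2}),\qquad\|F^\circ\|_{L^2(\mu)}\lesssim N^{-n\alpha-d/2}. \tag{20}$$
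The first bound holds without the indicator $\mathbf 1_{t<\tau}$, because the integrand is stopped. The second follows from Wick's formula, since (14) has $\lesssim N^{(n-1)d}$ terms.

### 5.3. The statistic for $\alpha<1$

Here $\gamma>1/2$. Let $F$ be cubic, with $\ell=0$. We first show that
$$\dot F(u(t))=\int\dot F\,d\mu+O(N^{1-4\alpha-\nu}). \tag{21}$$
By (15), $\dot F$ is $N$ times an average of products of four increments. Substitute $u=z+y$. By (12), every term containing $y$ is $O(N^{1-4\alpha-\nu})$.

For the purely Gaussian term, consider components of increments of $z$ with steps of length at most $\lambda$. Each has variance $\lesssim\lambda^{2\alpha}$. The covariance function $\mathsf c(x-x')$ of any two satisfies
$$\|\mathsf c\|_{L^2}^2\lesssim\sum_k|k|^{-4s}\min(1,\lambda|k|)^4\lesssim\lambda^{4\alpha+2\nu},$$
provided $4\alpha+2\nu\le4$ and $2\nu<d$. In Wick's formula for the variance of the spatial integral of a product of four increments, each pairing contains a factor $\mathsf c(x-x')$. That variance is thus $\lesssim\lambda^{8\alpha+\nu}$. Take $\lambda=|\eta|/N$, use Gaussian hypercontractivity, and integrate against $|\nabla\Phi|$. This proves (21).

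In the first two coordinates, choose
$$\kappa^0=\big((1,0),(0,2),(-1,-2)\big),\qquad(e_1^0,e_2^0,e_3^0)=\big((0,1),(-2,0),(2,-1)\big).$$
Put $e_i=\Pi_{\kappa_i}e_i^0$. Let $F^N$ be the form with symbol
$$\varphi(\kappa)[f_1,f_2,f_3]=m(\kappa)\prod_i(e_i\cdot f_i),$$
where $m\ge0$ is a smooth bump near $\kappa^0$ with $m(\kappa^0)=1$. Since $\widehat{B(u,u)}_k=i\,\Pi_k\sum_{p+q=k}(\hat u_p\cdot k)\hat u_q$, Wick's formula and a Riemann sum give
$$\int\dot F^Nd\mu=iN^{1-4\alpha}\Big(\int_{\kappa_1+\kappa_2+\kappa_3=0}\frac{m\,\Gamma}{\prod_i|\kappa_i|^{2s}}\,d\kappa_1d\kappa_2+O(N^{-1})\Big),$$
where
$$\Gamma(\kappa)=\sum_{\rm cyclic}|\kappa_1|^{2s}\big[(e_2\cdot\kappa_1)(e_3\cdot e_1)+(e_3\cdot\kappa_1)(e_2\cdot e_1)\big].$$
Direct evaluation gives $\Gamma(\kappa^0)=2-8\cdot4^s+6\cdot5^s$. This is positive by strict convexity of $x^s$, because $s>1$ and $4=\frac14\cdot1+\frac34\cdot5$. Take the support of $m$ so small that $\Gamma>0$ on it.

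Apply (21) and this computation to $F^N_{T-r}$, and insert the result in (17). With $c_N=N^{4\alpha+2\gamma-1}$, we obtain
$$c_N\big(F^N(u(T))-\mathcal M_{F^N}(T)\big)\longrightarrow-i\int_{\kappa_1+\kappa_2+\kappa_3=0}\frac{m\,\Gamma\;d\kappa_1d\kappa_2}{\prod_i|\kappa_i|^{2s}\,\sum_i|\kappa_i|^{2\gamma}}\ne0 \tag{22}$$
in $L^2(\{\tau>T\})$.

### 5.4. The statistics for $\alpha\ge1$

Fix $\ell\ne0$. Let $F$ have symbol $g(\kappa_1,\kappa_2)\,f_1\cdot f_2$, with $g$ scalar and symmetric. Put $g_0(\kappa)=g(\kappa,-\kappa)$ and $c_*=s(d-1)-1>0$.

**Lemma 5.**
$$N^{2\alpha}\dot F(u(t))=2ic_*\int g_0(\kappa)\,|\kappa|^{-2s-2}(\kappa\cdot\ell)(\kappa\cdot\hat u_\ell(t))\,d\kappa+O(N^{-\nu}).$$

*Proof.* Let $M=N^\theta$, with $\theta>0$ small. Write $f^\sharp=f-S_Mf$ and $w=S_Mu$. By frequency support, $\dot F(u)=\dot F(u^\sharp)+\mathcal L$, where $\mathcal L$ is the part linear in $w$.

*The term $\dot F(u^\sharp)$.* If $\alpha>1$, then $\|u^\sharp\|_{W^{1,\infty}}=O(M^{-\nu})$. So (16) and Lemma 4 give $\dot F(u^\sharp)=O(M^{-\nu}N^{-2\alpha})$.

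If $\alpha=1$, then $\|y^\sharp\|_{W^{1,\infty}}=O(M^{-\nu})$. So (15) gives
$$\dot F(u^\sharp)-\dot F(z^\sharp)=O(M^{-\nu}N^{-2+\varepsilon})\qquad\text{for every }\varepsilon>0 .$$
The Gaussian cubic form $\dot F(z^\sharp)$ has coefficients $\lesssim N$. All its frequencies exceed $M>|\ell|$, so it has no self-contractions. In each term one frequency is comparable to $N$ and another is $\gtrsim N$. Hence
$$\mathbb E|\dot F(z^\sharp)|^2\lesssim N^2\cdot N^{-2}\cdot N^{-2s}\cdot M^{-2}\le N^{-4}M^{-2}.$$
By hypercontractivity, in both cases $\dot F(u^\sharp)=O(N^{-2\alpha-\nu})$.

*The term $\mathcal L$.* We have
$$\mathcal L=2i\sum_{p+q+q'=\ell}g\Big(\frac{p+q}N,\frac{q'}N\Big)\big[(\hat w_p\cdot q)\hat u_q+(\hat u_q\cdot p)\hat w_p\big]\cdot\Pi_{p+q}\hat u_{q'} ,$$
where $|p|\le2M$ and $|q|,|q'|\sim N$. Incompressibility gives $(p+q)\cdot\hat u_{q'}=\ell\cdot\hat u_{q'}$ and $(p+q)\cdot\hat u_q=p\cdot\hat u_q$. Dropping $\Pi_{p+q}$ therefore changes each coefficient by at most $CM/N$.

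Symmetrise the first term in $(q,q')$, use $\hat w_p\cdot q'=\hat w_p\cdot\ell-\hat w_p\cdot q$, and Taylor expand $g$ at $(\kappa,-\kappa)$ with $\kappa=q/N$. Up to coefficient errors at most $CM^2/N$, the result is
$$i\sum_p\sum_{q+q'=\ell-p}\Big\{\big[(\hat w_p\cdot\kappa)(p\cdot\nabla g_0)+(\hat w_p\cdot\ell)g_0\big]\hat u_q\cdot\hat u_{q'}+2g_0\,(\hat u_q\cdot p)(\hat w_p\cdot\hat u_{q'})\Big\}. \tag{23}$$
By Cauchy–Schwarz and Lemma 4, those errors total $O(M^{d+2}N^{-1-2\alpha})$.

Take the components of $\hat w_p$ and $p$ outside the inner sum, and insert a cutoff in $q'$ that equals $1$ on all terms present. Each inner sum is then a combination of deterministic forms (14). By (19), we may replace these by their $\mu$-means, with total error $O(M^{d+2}N^{-2\alpha-\nu})$. Choose $\theta$ small enough that both errors gain a power of $N$ over $N^{-2\alpha}$.

Only $p=\ell$ has a nonzero mean. For that term, $\hat w_\ell=\hat u_\ell$ and $\hat u_\ell\cdot\ell=0$. After a Riemann sum, (23) becomes
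$$iN^{-2\alpha}\int|\kappa|^{-2s}(\hat u_\ell\cdot\kappa)\Big\{(d-1)\,\ell\cdot\nabla g_0-2g_0\frac{\ell\cdot\kappa}{|\kappa|^2}\Big\}d\kappa+O(N^{-2\alpha-\nu}).$$
Integrating the first term by parts gives the claim. ∎

Now let $F^N$ have $g(\kappa_1,\kappa_2)=m(\kappa_1)m(\kappa_2)$, with $m$ in the countable family
$$m(\kappa)=\chi(j(\kappa-\xi))+\chi(j(\kappa+\xi)),\qquad j\in\mathbb N,\ j\ge4,\quad\xi\in\mathbb Q^d,\ 1\le|\xi|\le2 .$$
Put $c_N=N^{2\alpha+2\gamma}$. Lemma 5, formula (17) and the continuity of $t\mapsto\hat u_\ell(t)$ give
$$c_N\big(F^N(u(T))-\mathcal M_{F^N}(T)\big)\longrightarrow-ic_*\int m^2|\kappa|^{-2s-2\gamma-2}(\kappa\cdot\ell)(\kappa\cdot\hat u_\ell(T))\,d\kappa \tag{24}$$
in $L^2(\{\tau>T\})$.

If these limits vanish for every $m$, then letting $j\to\infty$ shows that $(\xi\cdot\ell)(\xi\cdot\hat u_\ell(T))=0$ for all $\xi$. Hence $\hat u_\ell(T)=0$. So **the limits (24) vanish for all $m$ and $\ell$ only if $u(T)=0$.**

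### 5.5. Averaging over scales

In both regimes $\int F^Nd\mu=0$, and the failure of (E) says exactly that $c_NN^{-n\alpha-d/2}\le1$. Take $N_j=(2C_1^2)^j$, so that the forms $F^{N_j}$ involve disjoint frequency annuli. Define
$$Y_J=\frac1J\sum_{j=1}^Jc_{N_j}F^{N_j}.$$
Under $\mu$ the summands are independent and centred, and they are bounded in $L^2$ by (20). Thus $\|Y_J\|_{L^2(\mu)}^2\lesssim1/J$, and $Y_{J^2}\to0$ almost surely.

Let $\mathcal G$ be the set of nonzero $f\in H$ such that $Y_{J^2}(f)\to0$ for each of the countably many statistics chosen above. Then $\mu(\mathcal G)=1$, and $\mathcal G$ depends only on $d,\alpha,\gamma$.

The stochastic integrals $c_{N_j}\mathcal M_{F^{N_j}}(T)$ are driven by disjoint sets of modes of $W$, so they are orthogonal. They are bounded in $L^2$ by (20), so their averages tend to zero. On $\{\tau>T\}$, therefore, $Y_J(u(T))$ converges in $L^2$ to the limit in (22) or (24).

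On $\{\tau>T,\ u(T)\in\mathcal G\}$, all those limits must vanish almost surely. For $\alpha<1$ this contradicts (22). For $\alpha\ge1$ it forces $u(T)=0\notin\mathcal G$. The event is therefore null. Letting $R\to\infty$ proves Theorem B. ∎

## 6. Leray solutions and the corollary

Let $d=3$ and $\gamma=1$, and now let $z$ solve the linear equation with $z(0)=0$. A *Leray solution* is an adapted, weakly continuous, $H$-valued distributional solution of (1), on any stochastic basis, with the following property. Almost surely, $w=u-z$ belongs to $L^\infty_{\rm loc}H\cap L^2_{\rm loc}H^1$, and
$$\tfrac12\|w(t)\|_{L^2}^2+\int_r^t\|\nabla w\|_{L^2}^2\le\tfrac12\|w(r)\|_{L^2}^2+\int_r^t\langle u\cdot\nabla w,z\rangle \tag{25}$$
for almost every $r$ and all $t\ge r$. These are the energy martingale solutions of [R2].

An *almost sure Markov family* consists of Leray solutions from each $x\in H$. We use only that their marginals $\mathcal P_t(x,\cdot)$ are jointly measurable and that, for each $x$, almost every $r$, and all $t>r$,
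$$\mathcal P_t(x,E)=\int\mathcal P_r(x,dy)\,\mathcal P_{t-r}(y,E). \tag{26}$$
For trace-class noise, such families exist by the main theorem of [R2].

### Proof of Theorem C

Fix $a\in(0,\alpha)$.

*Weak–strong uniqueness.* Argue pathwise. Call $r$ *good* if $w(r)\in H^1$ and (25) holds from $r$. Almost every $r$ is good. For good $r$, the estimate
$$\|e^{t\Delta}\Pi\operatorname{div}f\|_{L^6}\lesssim t^{-3/4}\|f\|_{L^3}$$
gives a local mild solution $\bar u$, continuous in $L^6$, with $\bar u(r)=u(r)$ and the same noise. Its existence time is bounded below in terms of $\|w(r)\|_{H^1}$ and a local bound on $\|z\|_{L^\infty}$. By parabolic smoothing, for $t>r$ it is the $\mathcal C^a$ solution of Section 2.

Since $\bar u\otimes\bar u\in L^2_{t,x}$, the field $\bar u-z$ lies in the energy class and satisfies the energy equality. Combine this equality with (25) and the equation for $\langle w,\bar u-z\rangle$, as in Serrin's argument [S]. For $D=u-\bar u$ we get
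$$\tfrac12\|D(t)\|_{L^2}^2+\int_r^t\|\nabla D\|_{L^2}^2\le\int_r^t\langle D\cdot\nabla D,\bar u\rangle\lesssim\int_r^t\|\bar u\|_{L^6}\|D\|_{L^2}^{1/2}\|\nabla D\|_{L^2}^{3/2}.$$
By the Young and Gronwall inequalities, $u=\bar u$ throughout the lifetime of $\bar u$.

*Restarting at rational times.* For rational $q>0$, let $\Omega_q\in\mathcal F_q$ be the event that $u\in C([q',q];\mathcal C^a)$ for some rational $q'<q$. On $\Omega_q$, let $\zeta_q$ be the lifetime of the mild solution from $u(q)$ driven by $W(q+\cdot)-W(q)$. Applying weak–strong uniqueness from a good time in $(q',q)$ shows that this solution equals $u(q+\cdot)$ on $[0,\zeta_q)$. Consequently, for $t>q$,
$$\mathbb P\big(\Omega_q,\ \zeta_q>t-q,\ u(t)\in E\big)=\mathbb E\big[\mathbf 1_{\Omega_q}P_{t-q}(u(q),E)\big]. \tag{27}$$

Pathwise, almost every $t$ is a density point of $\{r\text{ good}:\|w(r)\|_{H^1}\le n\}$ for some $n$. The existence time from that set is locally bounded below. So such a $t$ lies in the interior of an interval on which $u$ is a mild $\mathcal C^a$ solution. By Fubini's theorem,
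$$\mathbb P\Big(\bigcup_{q<t}\Omega_q\cap\{\zeta_q>t-q\}\Big)=1\qquad\text{for almost every }t. \tag{28}$$

*Conclusion.* For $d=3$ and $\gamma=1$, condition (E) reads $\alpha>1/2$.

If $\alpha\le1/2$, take $E=\mathcal G$ in (27). Theorem B and (28) give part 2.

If $\alpha>1/2$, Theorem A with (27) and (28) gives $\mathrm{Law}(u(t))\ll\mu$ for almost every $t$. For *every* $t>0$, applying (28) at an earlier time provides a rational $q<t$ with $\mathbb P(\Omega_q)>0$. By Theorem A, the right side of (27) is then positive whenever $\mu(E)>0$. Thus $\mu\ll\mathrm{Law}(u(t))$.

Finally, consider an almost sure Markov family, and fix $x$, $t>0$ and $E$ with $\mu(E)=0$. For every $y$ we have $\mathcal P_r(y,E)=0$ for almost every $r$. By Fubini's theorem, almost every $r\in(0,t)$ has all three of these properties:

- $\mathcal P_{t-r}(\cdot,E)=0$ holds $\mu$-almost everywhere;
- $\mathcal P_r(x,\cdot)\ll\mu$;
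- identity (26) holds.

Any such $r$ gives $\mathcal P_t(x,E)=0$. ∎

### Proof of Corollary D

1. In the stated range, [CHT, Proposition 2.1] asserts that solutions are global and that an invariant probability measure on $\mathcal C^a$ exists. Condition (E) holds, so every invariant measure is equivalent to $\mu$ by Theorem A. Distinct ergodic measures are mutually singular, so the invariant measure is unique.

2. Let $E\subset(\varepsilon,\infty)$ be a Lebesgue-null Borel set. For every $y$ we have $\int_0^\varepsilon\mathbb P_y(\zeta+t\in E)\,dt=0$. Hence there is $t\in(0,\varepsilon)$ with $\mathbb P_y(\zeta+t\in E)=0$ for $\mu$-almost every $y$. By the Markov property and Theorem A,
$$\mathbb P_x(\zeta\in E)=\int P_t(x,dy)\,\mathbb P_y(\zeta+t\in E)=0 .$$
Since $\varepsilon>0$ is arbitrary, the claim follows. ∎
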